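\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\newtheorem*{rem}{Remark}
\newtheorem*{sketch}{Outline of the argument}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\AP}{\mathfrak{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}

\title[Equations in the Hadamard ring of D-finite series]{Equations in the Hadamard ring of D-finite series, and Hilbert irreducibility along orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

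\begin{document}

\begin{abstract}
By a theorem of Ferretti and Zannier, a monic equation whose coefficients are linear recurrences, and which can be solved term by term in a number field, is solved by a linear recurrence. We extend this, and with it Pisot's $d$-th root conjecture, to recurrences with polynomial coefficients. We also prove a Hilbert irreducibility theorem along the orbits of an arbitrary rational map: the times at which an orbit lifts to a rational point of a finite cover form finitely many arithmetic progressions and a set of density zero. These results use the recently announced Bombieri--Lang theorem. The main work is an unconditional geometric statement: fibred products of independent pull-backs of a cover by the iterates of a rational map dominate varieties of general type.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a finitely generated field of characteristic $0$, for instance a number field. A sequence $\{a(n)\}_{n\in\N}$ of elements of $k$ is \emph{holonomic} if
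\[
p_m(n)a(n+m)+\dots+p_0(n)a(n)=0
\]
for all large $n$, where the $p_i\in k[t]$ are not all zero. This happens exactly when $\sum a(n)x^n$ is \emph{D-finite}, that is, satisfies a linear differential equation over $k(x)$. Holonomic sequences are closed under termwise sums and products, under restriction to arithmetic progressions and under interlacing (see \cite{St}).

\begin{defin}
The \emph{Hadamard ring of D-finite series} $\mc D(k)$ is the ring of holonomic sequences over $k$, with termwise operations. The sequences satisfying a recurrence with constant coefficients form a subring $\mc H(k)$.
\end{defin}

Given sequences $b_0,\dots,b_{d-1}$, consider the equations
\begin{equation}\label{problem}
Y^d+b_{d-1}(n)Y^{d-1}+\dots+b_0(n)=0,\qquad n\in\N.
\end{equation}
Pisot conjectured that if $b\in\mc H(k)$ and every $b(n)$ is a $d$-th power in $k$, then $b$ is the $d$-th power of a recurrence. Zannier proved this in \cite{Z00}. The case of a general equation was a conjecture of van der Poorten.

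\begin{thm*}[Ferretti, Zannier \cite{FZ}]
Let $k$ be a number field and $b_0,\dots,b_{d-1}\in\mc H(k)$. If \eqref{problem} has a solution in $k$ for every $n$, then it has a solution in $\mc H(k')$ for some finite extension $k'/k$.
\end{thm*}

This result led to Hilbert irreducibility theorems over linear groups \cite{Co}, tori \cite{Z10} and abelian varieties \cite{CDJLZ}. For other work on roots in $\mc H(k)$ see \cite{CZ} and the recent preprint \cite{Go}. In these problems the relevant points move in a subgroup of an algebraic group. Holonomic sequences have no such structure, and Dimitrov asked in \cite[\S1.8]{Di} whether a theorem of this type holds for the coefficients of $G$-functions.

We treat the whole ring $\mc D(k)$. Our Diophantine input is the following statement, which we call (BL).

\begin{thm*}[Bombieri--Lang; {\cite[Theorem C(i)]{OA}}]
Over a finitely generated field of characteristic $0$, the rational points of a geometrically integral variety of general type and of positive dimension are not Zariski dense.
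\end{thm*}

The preprint \cite{OA} is very recent and we have not verified it. The number field case has also been announced by Alp\"oge (see \cite[\S1.4]{Tu}). It is the only unpublished result we use, and we use it once, in Step \ref{useBL}. The statements depending on it are marked, and a reader who does not wish to rely on \cite{OA} should regard them as conditional.

\begin{thm}[using (BL)]\label{main}
Let $b_0,\dots,b_{d-1}\in\mc D(k)$. If \eqref{problem} has a solution in $k$ for every $n$, then it has a solution in $\mc D(k)$.
\end{thm}

In fact we describe almost all solutions, without assuming that any exist. By the \emph{density} of $A\subset\N$ we always mean the upper Banach density $\lim_{l\to\infty}\max_n |A\cap[n,n+l)|/l$. Arithmetic progressions are infinite.

\begin{thm}[using (BL)]\label{main2}
Let $b_0,\dots,b_{d-1}\in\mc D(k)$. There is a finite, possibly empty, set of pairs $(\AP_j,a_j)$, with $\AP_j$ an arithmetic progression and $a_j\in\mc D(k)$, such that:
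\begin{enumerate}[i)]
\item $a_j(n)$ solves \eqref{problem} for every $n\in\AP_j$;
\item for $n$ outside a set of density zero, each solution of \eqref{problem} in $k$ equals $a_j(n)$ for some $j$ with $n\in\AP_j$.
\end{enumerate}
\end{thm}

\begin{rem}
The equation $Y^2=n$ shows that the exceptional set can be infinite. Our method does not decide when it is finite.
\end{rem}

\begin{cor}[using (BL)]\label{pisot}
\leavevmode
\begin{enumerate}[i)]
\item Let $b\in\mc D(k)$. If $b(n)$ is a $d$-th power in $k$ for all $n$, then $b$ is a $d$-th power in $\mc D(k)$. If $b(n)$ is a $d$-th power for a set of $n$ of positive density, then $b$ agrees on an arithmetic progression with a $d$-th power in $\mc D(k)$.
\item If in Theorem \ref{main} $k$ is a number field and the series $\sum b_j(n)x^n$ are $G$-functions, then so is the generating series of the solution.
\end{enumerate}
\end{cor}

Part ii) answers Dimitrov's question for monic equations. Some such restriction is needed: the solution of $(2^n+1)Y=1$ is not holonomic, since its generating series has infinitely many poles.

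Linearity of the recurrences matters only at the very end of the proof. Let $X$ be a quasi-projective variety and $\phi\colon X\dashrightarrow X$ a rational map, both over $k$. By an \emph{orbit} we mean a sequence $x_n\in X(k)$ such that $\phi$ is defined at $x_n$ and $x_{n+1}=\phi(x_n)$.

\begin{thm}[using (BL)]\label{orbits}
Let $\{x_n\}$ be an orbit, let $\pi\colon V\to X$ be a finite morphism over $k$, and put $\mc N=\{n\in\N : x_n\in\pi(V(k))\}$.
\begin{enumerate}[i)]
\item $\mc N$ is the union of finitely many arithmetic progressions and a set of density zero.
\item Suppose that the orbit is Zariski dense and $\mc N$ has positive density. Then there are an integer $m\ge1$, a geometrically integral variety $V'$ with $\dim V'=\dim X$, and rational maps $s\colon V'\dashrightarrow V$ and $\psi\colon V'\dashrightarrow V'$, all over $k$, such that $\pi\circ s$ is dominant and
\[
(\pi\circ s)\circ\psi=\phi^m\circ(\pi\circ s).
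\]
\end{enumerate}
\end{thm}

Thus an orbit can lift often only if the dynamics lifts. For maps of $\mathbb P^1$ of degree at least $2$, statement i) with a finite exceptional set is the arithmetic dynamical Mordell--Lang conjecture of Cahn, Jones and Spear \cite{CJS}. It was proved by Pakovich \cite{Pa} and by Hyde and Zieve (see \cite{Hy}). When $\pi$ is a closed immersion, i) is a theorem of Bell, Ghioca and Tucker \cite{BGT}, which we shall use.

\begin{cor}[using (BL)]\label{auto}
Let $\phi$ be an automorphism of $X$, let the orbit be Zariski dense, and let $\pi$ be a finite surjective morphism of normal geometrically integral varieties. If some geometric component of the branch divisor of $\pi$ is not periodic under $\phi$, then $\mc N$ has density zero.
\end{cor}

One cannot simply apply (BL) to $V$, which may well be a rational variety. We shall look at several indices at once, as Vojta \cite{Vo} does for B\"uchi's problem and in the spirit of \cite{CHM}. The difficulty is to show that this always leads to varieties of general type, whatever the map and the cover. That is the content of the next theorem, which does not depend on (BL).

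\begin{thm}\label{geom}
Over an algebraically closed field of characteristic $0$, let $\phi$ be a dominant rational self-map of a variety $X$, and let $V\to X$ be dominant and generically finite of degree $d\ge2$. For finite $I\subset\N$ let $V_I$ be the fibred product, over a small open subset of $X$, of the pull-backs of $V$ by the $\phi^i$, $i\in I$. Assume that every $V_I$ is irreducible. Then each subset of $\N$ of positive density contains a finite set $I$ such that $V_I$ has a dominant rational map to a variety of general type of positive dimension.
\end{thm}

The following notation is used throughout.
\begin{description}
\item[$\cl F$] an algebraic closure of the field $F$
\item[$\sigma$] an extension of $\phi^*$ to the algebraic closure of the function field
\item[$\AP$] an arithmetic progression
\item[$A$; $I$, $J$] an infinite subset of $\N$; finite subsets of $\N$
\item[$K_X$] the canonical class of $X$
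\end{description}
A \emph{model} of a function field is a smooth projective variety with that function field. Branch divisors are reduced.

\section{Preliminary reductions}

We divide the argument into steps. The three in this section bring us to the situation of Theorem \ref{geom}, which is proved in the next section. First we record a combinatorial fact.

\begin{lemma}[Bergelson]\label{berg}
If $A\subset\N$ has positive density, there is a set $A^*\subset\N$ of positive density such that $\{n\in\N: n+I\subset A\}$ has positive density for every finite $I\subset A^*$.
\end{lemma}

\begin{proof}
Choose a translation invariant mean $\mu$ on $\N$ with $\mu(A)>0$, and view it as a probability measure on $\beta\N$. It vanishes on sets of density zero. The sets $\{n:n+i\in A\}$, $i\in\N$, have the same positive measure. By the intersectivity lemma of \cite{Be}, any such sequence of sets has a subsequence, indexed by a set of positive upper density, all of whose finite intersections have positive measure.
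\end{proof}

\begin{step}\label{dense}
Passage to a Zariski dense orbit.
\end{step}

The closures of the tails $\{x_n:n\ge n_0\}$ decrease, so they are constant for large $n_0$. Let $X_1,\dots,X_m$ be the components of the limit. The closures of their images under $\phi$ are irreducible and have the same union as the $X_j$, so $\phi$ permutes the $X_j$. The permutation is a cycle, because a single orbit is dense in the union. Hence each of the $m$ sequences $\{x_{n_0+j+mn}\}_n$ is a dense orbit of $\phi^m$ on one component.

Our problems can be treated on each of these progressions separately, and are trivial when the component is a point. So we may assume that the orbit is dense in $X$ and that $\dim X\ge1$. Then $X$ is geometrically integral and $\phi$ is dominant. Dropping some initial terms, we also assume that $x_0$ is a smooth point.

\begin{lemma}\label{dml}
If $Z\subsetneq X$ is closed, then $\{n:x_n\in Z\}$ has density zero.
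\end{lemma}

\begin{proof}
By \cite{BGT} this set consists of finitely many progressions and a set of density zero. If it contained a progression, a tail of the orbit would lie in the closures of finitely many iterated images of $Z$, and would not be dense.
\end{proof}

\begin{step}
Algebraic functions as sequences.
\end{step}

Put $F_k=k(X)$ and $F=\cl k(X)$. Extend $\phi^*$ to a $\cl k$-automorphism $\sigma$ of $\cl F$, and let $\sigma$ act on polynomials through their coefficients. A regular system of parameters at $x_0$ defines a valuation of $F_k$ centred at $x_0$ with residue field $k$, as in the Lang--Nishimura lemma. Extend it to a place
\[
v\colon\cl F\to\cl k\cup\{\infty\}
\]
which is the identity on $\cl k$. To each $y\in\cl F$ we attach the sequence
\[
y(n)=v(\sigma^ny).
\]
If $y\in F$ is regular at $x_n$, then $\sigma^ny$ is regular at $x_0$ and $y(n)=y(x_n)$.

\begin{step}
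Making the shifts of an equation independent.
\end{step}

The next lemma is a form of known structure results for difference fields (Babbitt \cite{Ba}) and for group shifts (Kitchens \cite{Ki}). We prove the version we need.

\begin{lemma}\label{indep}
Let $f\in F_k[Y]$ be monic. There are integers $c_0\ge0$, $c\ge1$ and a finite extension $F'/F$, Galois over $F_k$ and with $\sigma F'\subset F'$, such that every root $y$ of $\sigma^{c_0}f$ satisfies
\[
[F'(y,\sigma^cy,\dots,\sigma^{c(n-1)}y):F']=[F'(y):F']^n\qquad\text{for all }n\ge1.
\]
\end{lemma}

\begin{proof}
The formula $\tau(\gamma)=\sigma^{-1}\gamma\sigma$ defines an endomorphism of $\Gal(\cl F/F)$. Let $G$ be the group of permutations of the roots of $f$, and define
\[
\rho\colon\Gal(\cl F/F)\to G^{\N}
\]
by letting $\rho(\gamma)_i$ be the permutation induced by $\tau^i(\gamma)$. Since $\gamma\sigma^i=\sigma^i\tau^i(\gamma)$, this coordinate describes the action of $\gamma$ on the roots of $\sigma^if$. The image $\mc G$ of $\rho$ is a closed subgroup, and $S\mc G\subset\mc G$, where $S$ is the shift.

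Let $\alpha(j,n)$ be the order of $\{g_n: g\in S^j\mc G,\ g_0=\dots=g_{n-1}=1\}$. We have $\alpha(j,n+1)\le\alpha(j+1,n)\le\alpha(j,n)$. So $\alpha$ equals its minimum when $j$ and $n$ are both large, and for each of the finitely many remaining $n$ it is eventually constant in $j$. Hence there is $c_0$ with $\alpha(c_0+1,n)=\alpha(c_0,n)$ for all $n$. The projection of $S^j\mc G$ to the first $n$ coordinates has order $\alpha(j,0)\cdots\alpha(j,n-1)$, so $S^{c_0+1}\mc G=S^{c_0}\mc G$. Replacing $f$ by $\sigma^{c_0}f$, we may assume that $S\mc G=\mc G$.

Let $\mc K_n$ be the kernel of $S^n$ on $\mc G$, and let $\mc K$ be the closure of $\bigcup\mc K_n$. Then $S\mc K_{n+1}=\mc K_n$ and $|\mc K_n|=h^n$, where $h=|\mc K_1|$. Let $\mc G_n$ be the projection of $\mc G$ to the first $n$ coordinates. Deleting the first coordinate maps $\mc G_{n+1}$ onto $\mc G_n$, and by compactness the kernel has order $h$ for large $n$. Thus $|\mc G_n|/h^n$ is bounded. As $\mc K_n$ injects into $\mc G_n$, the group $\mc K$ has finite index in $\mc G$.

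Let $F'$ be the fixed field of $\rho^{-1}(\mc K)$. It is the intersection, over $n$, of the fields generated over $F$ by the roots of all the $\sigma^if$ with $i\ge n$. Therefore it is Galois over $F_k$ and stable under $\sigma$.

Finally let $H\subset G$ be the group of zeroth coordinates of elements of $\mc K$. Since $S\mc K\subset\mc K$, we have $\mc K\subset H^{\N}$. Choose $c\geq 1$ such that $\mc K_c$ already maps onto $H$. Then every element of $H$ is the coordinate of index $ci$ of an element of $\mc K_{c(i+1)}$, and such an element has trivial coordinates from the index $c(i+1)$ on. It follows that the coordinates of index $0,c,\dots,c(n-1)$ map $\mc K$ onto $H^n$. So $(y,\sigma^cy,\dots,\sigma^{c(n-1)}y)$ has $|Hy|^n$ conjugates over $F'$.
\end{proof}

\begin{sketch}
We factor the shifted equation over $F'$. Its linear factors give the solutions along progressions. Suppose that a factor of degree at least $2$ had a root in $k$ for a set of $n$ of positive density. Lemma \ref{berg} would then put a dense set of rational points on many of the fibred products $V_I$, and Theorem \ref{geom} would contradict (BL).

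To prove Theorem \ref{geom} we first dispose, by induction, of the covers that come from a variety of lower dimension. In the remaining case we show that the canonical class of some $V_I$ becomes big after averaging over the sheets of $V_I\to X$. For a cover which is not Galois this is weaker than being of general type. We close the gap with a law of large numbers: a suitably weighted sum of many independent copies of an ample divisor is almost as positive as its average.
\end{sketch}

\section{Towers of covers and varieties of general type}

In this section $\Omega$ is an algebraically closed field of characteristic $0$, and $F$ is a function field of transcendence degree $r$ over $\Omega$. Results quoted over $\mathbb C$ apply by the Lefschetz principle. We fix an $\Omega$-automorphism $\sigma$ of $\cl F$ with $\sigma F\subset F$, and an element $y\in\cl F$ of degree $d\ge2$ over $F$. For a subset $I$ of $\N$ let
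\[
M_I=F(\sigma^iy:i\in I),
\]
and let $N_I$ be the Galois closure of $M_I/F$. We write $M_i$, $N_i$ when $I=\{i\}$. The hypothesis of Theorem \ref{geom} reads
\begin{equation}\label{disjoint}
[M_I:F]=d^{|I|}\qquad\text{for all finite }I.
\end{equation}
Call a finite set $I$ \emph{good} if $M_I$ contains the function field of a variety of general type of positive dimension. As $M_{I+j}=F\sigma^j(M_I)$, the translates $I+j$, $j\geq 0$, of a good set are good. We must prove the following.

\begin{thm*}[Theorem \ref{geom}, second form]
Under \eqref{disjoint}, every set of positive density contains a good set.
\end{thm*}

We argue by induction on $r$. The case $r=0$ is empty, since $d\ge2$.

\begin{step}
The smallest field from which the covers come.
\end{step}

Let $A\subset\N$ be infinite. We say that an algebraically closed field $E$, with $\Omega\subset E\subset\cl F$, \emph{absorbs} $A$ if $N_AE$ is finite over $FE$.

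\begin{lemma}\label{absorb}
There is a smallest field $E(A)$ absorbing $A$. Moreover:
\begin{enumerate}[i)]
\item $E(A)$ is the algebraic closure of $E(A)\cap F$;
\item $E(A')\subset E(A)$ for infinite $A'\subset A$, and $E(A+m)=\sigma^mE(A)$ for $m\ge0$;
\item if $E(A)=\cl F$ and $Z$ is a model of a finite extension $L/F$, then for some finite $I\subset A$ the branch divisor of $LN_I/L$ on $Z$ is big.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be a model of a finite extension $L/F$. Let $\mc B$ be the set of prime divisors of $Z$ that ramify in some $LN_i$, $i\in A$. Suppose that $E$ is the algebraic closure of $E\cap L$. Call a prime divisor \emph{vertical} for $E$ if it occurs in the divisor of a function in $E\cap L$. We claim that
\begin{equation}\label{crit}
E\text{ absorbs }A\iff\text{all but finitely many members of $\mc B$ are vertical.}
\end{equation}
Neither side changes when we blow up $Z$. So we may assume that $E\cap L$ is the function field of the base of a fibration of $Z$. The geometric generic fibre is a smooth projective variety over $E$ with function field $LE$. Its prime divisors that ramify in some $LN_iE$ are the components of the traces of the non-vertical members of $\mc B$. If $E$ absorbs $A$, they are finite in number. Conversely, if they are finite in number, then by purity the $LN_iE$ come from \'etale covers of degree at most $d!$ of one open set. There are finitely many such covers, because the fundamental group is topologically finitely generated. This proves \eqref{crit}.

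For a cofinite subset $\mc B'\subset\mc B$, let $E'$ be the algebraic closure of the field generated by the functions in $L$ whose divisor is supported on $\mc B'$. Then $E'$ absorbs $A$. Indeed $Z$, the inclusion $F\subset L$, the map $\sigma|_F$ and the minimal polynomial of $y$ are defined over a finitely generated field $\Omega_0$, and hence so are the branch divisors of all the $LN_i$. We may remove finitely many members of $\mc B'$ and group the rest into prime divisors over $\Omega_0$. Their classes lie in a finitely generated group, by the Mordell--Weil and N\'eron--Severi theorems \cite[Ch.~6]{La}. So there are finitely many of them such that each of the others is linearly equivalent to a combination of these. Each of the others is then vertical for $E'$, and \eqref{crit} applies.

Now suppose that $E_1$ and $E_2$ absorb $A$. Choose $L$ containing transcendence bases of both, and $Z$ on which each basis defines a morphism to a projective space. By \eqref{crit}, the set $\mc B'$ of members of $\mc B$ that are vertical for both fields is cofinite. A function with divisor supported on $\mc B'$ is regular on the generic fibres of the two morphisms, so it lies in $E_1\cap E_2$. Thus $E_1\cap E_2\supset E'$ absorbs $A$. An absorbing field of least transcendence degree is therefore the smallest one.

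By uniqueness $E(A)$ is stable under $\Gal(\cl F/F)$. So it contains the coefficients of the minimal polynomials over $F$ of its elements, which gives i). Statement ii) follows from the definition, because $N_{A+m}=F\sigma^m(N_A)$ and $F$ is finite over $\sigma^mF$. In case iii) we have $E'=\cl F$. Hence there are $r$ algebraically independent functions whose divisors are supported on finitely many members of $\mc B$, and the sum of these members is big.
\end{proof}

\begin{lemma}\label{descent}
If $A$ has positive density and $E(A)\ne\cl F$, then $A$ contains a good set.
\end{lemma}

\begin{proof}
Replace $A$ by a subset of positive density for which $E=E(A)$ has least transcendence degree. Then $E(A')=E$ for every $A'\subset A$ of positive density. Applying Lemma \ref{berg} to two elements of $A^*$, we find $m\ge1$ and a set $A'$ of positive density with $A'\subset A$ and $A'+m\subset A$. Hence $\sigma^mE=E$.

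Choose $n$ with $d^n>[N_AE:FE]$. By Lemma \ref{berg} there is a set $I$ of $n$ elements such that $\{j:I+j\subset A\}$ has positive density. Replace $m$ by a multiple larger than the diameter of $I$. After translating $I$, we may assume that
\[
A^\flat=\{j\in\N:I+mj\subset A\}
\]
has positive density and contains $0$.

Put $F^\flat=F\cap E$ and $M_I\cap E=F^\flat(z)$, and let $d^\flat$ be the degree of $z$ over $F^\flat$. The extensions $F/F^\flat$ and $M_I/F^\flat(z)$ are regular. So $z$ has degree $d^\flat$ over $F$ too, and $[M_IE:FE]=d^n/d^\flat$. By the choice of $n$ we get $d^\flat\ge2$.

By \eqref{disjoint}, $F$ and $\sigma^{mj}M_I$ are linearly disjoint over $\sigma^{mj}F$. Hence $\sigma^{mj}z$ has degree $d^\flat$ over $F$. These elements lie in the fields $M_{I+mj}$, which are linearly disjoint over $F$. So any $l$ of them generate an extension of degree $(d^\flat)^l$ of $F$, and therefore also of $F^\flat$. Thus $(F^\flat,\sigma^m,z)$ satisfies \eqref{disjoint}. By induction $A^\flat$ contains a set $J$ that is good for this triple, and then $I+mJ\subset A$ is good.
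\end{proof}

\begin{step}
The branch divisor eventually outweighs the canonical class.
\end{step}

We use three results of birational geometry.
\begin{enumerate}[(A)]
\item \cite[Corollary 1.3.3]{BCHM} If $(X,\Delta)$ is a projective $\Q$-factorial klt pair and $K_X+\Delta$ is not pseudoeffective, then some minimal model program for $K_X+\Delta$ ends with a Mori fibre space.
\item \cite[Theorem 1.1]{Bi} Fix $\varepsilon>0$. The projective varieties $T$ of given dimension that carry a boundary $\Delta$, with $(T,\Delta)$ $\varepsilon$-log canonical and $-(K_T+\Delta)$ nef and big, form a bounded family.
\item \cite[Theorem 4.2]{PS}, which is unconditional by (B). A finite group acting on a smooth projective rationally connected variety has a subgroup with a fixed point, whose index is bounded in terms of the dimension.
\end{enumerate}
We also need the logarithmic ramification formula. Let $g\colon W\to X$ be a generically finite surjective morphism of smooth projective varieties, let $K_{W/X}\geq 0$ be the divisor of its Jacobian, and let $B$ be a reduced simple normal crossing divisor on $X$. Then
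\begin{equation}\label{logram}
\ord_w(g^*B)\le\ord_w(K_{W/X})+1\qquad\text{for each prime divisor $w$ of $W$.}
\end{equation}

\begin{lemma}\label{genus}
Assume $E(A)=\cl F$. For each $g$ there is a finite $I\subset A$ such that the models of $N_I$ have no covering family of curves of geometric genus at most $g$.
\end{lemma}

\begin{proof}
For finite $I\subset A$ consider the maximal rationally connected fibration of a model of $N_I$. Let $E_I\subset\cl F$ be the algebraic closure of the function field of its base. This fibration is functorial for dominant rational maps \cite[IV.5]{Ko}, so $E_I$ increases with $I$. Hence it equals a fixed field $E$ for all $I$ containing some $I_0$.

For such $I$, the field $N_IE$ is the function field of a rationally connected variety over $E$ of dimension at most $r$. The group $\Gal(N_IE/FE)$ acts faithfully on a suitable model of it, and its exponent divides $d!$. By (C), a subgroup of bounded index fixes a point, and so embeds in $GL_r(E)$ through the tangent space. By Jordan's theorem, finite subgroups of $GL_r(E)$ of bounded exponent have bounded order. So $[N_IE:FE]$ is bounded, which means that $E$ absorbs $A$. Therefore $E=\cl F$, and a model $Z_0$ of $N_{I_0}$ is not uniruled. By \cite{BDPP}, $K_{Z_0}$ is pseudoeffective.

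Using Lemma \ref{absorb} iii), choose finite sets $I_0\subset I_1\subset\cdots$ in $A$ and models $Z_a$ of $N_{I_a}$, with morphisms $Z_{a+1}\to Z_a$, such that the branch divisor $D_a$ of $N_{I_{a+1}}/N_{I_a}$ on $Z_a$ is big. Every prime divisor of $Z_{a+1}$ lying over $D_a$ is either exceptional or, the extension being Galois, ramified. In both cases it occurs in $K_{Z_{a+1}/Z_a}$, which is therefore big.

Thus $K_{Z_a}$ is the sum of a pseudoeffective divisor and of $a$ big Cartier divisors. A general member $C$ of a covering family of curves on $Z_a$ then has $K_{Z_a}\cdot C\ge a$. On the other hand the normal sheaf of its normalization is generically generated by sections, so $K_{Z_a}\cdot C\le2g(C)-2$. It suffices to take $a>2g-2$.
\end{proof}

\begin{prop}\label{branch}
Assume $E(A)=\cl F$. There are a finite set $I\subset A$ and a model $X$ of $F$ such that the branch divisor $B$ of $M_I/F$ on $X$ has simple normal crossings and $K_X+\frac1{2d}B$ is big.
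\end{prop}

\begin{proof}
Put $t=1/(4d)$. For finite $J\subset A$ choose a model $X_1$ of $F$ on which the branch divisor $B_1$ of $M_J$ has simple normal crossings. It is also the branch divisor of $N_J$. We first show that $K_{X_1}+tB_1$ is pseudoeffective for some $J$.

Suppose that it is not, for a given $J$. By (A) there is a birational contraction $X_1\dashrightarrow X'$ to a Mori fibre space. Let $B'$ be the image of $B_1$. Discrepancies do not decrease along the program, so $(X',tB')$ is $\frac12$-log canonical. The same holds on the geometric generic fibre $T$, where $-(K_T+tB'|_T)$ is ample. By (B), $T$ has a projective embedding of bounded degree. Here and below the bounds depend only on $r$ and $d$.

Let $C\subset T$ be a curve cut out by general hyperplanes. It is smooth, has bounded degree and genus, and avoids the singular locus of $X'$. By adjunction
\[
tB'\cdot C<-K_T\cdot C=(\dim T-1)\deg C+2-2g(C),
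\]
so $C$ meets $B'$ in a bounded number of points. Hence $\pi_1(C\setminus B')$ has a bounded number of homomorphisms to the symmetric group $S_d$.

Every prime divisor of $X'$ comes from $X_1$. By purity, the normalization of $X'$ in $N_J$ is therefore \'etale over $C\setminus B'$. Its Galois group lies in a power of $S_d$, so its monodromy group over $C\setminus B'$ has bounded order. By the Hurwitz formula the components of the preimage of $C$ have bounded genus. As $C$ varies they form a covering family of a model of $N_J$. Lemma \ref{genus} excludes this for a suitable $J$, which we now fix.

By Lemma \ref{absorb} iii) there is a finite $I$, with $J\subset I\subset A$, such that the branch divisor $D$ of $M_I$ on $X_1$ is big. Take a model $\mu\colon X\to X_1$ on which the branch divisor $B$ of $M_I$ has simple normal crossings, and write
\[
K_X+2tB=\mu^*(K_{X_1}+tB_1)+\Theta,\qquad \Theta=K_{X/X_1}+2tB-t\mu^*B_1.
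\]
The strict transform of a component of $D$ has coefficient at least $t$ in $\Theta$. An exceptional divisor has some multiplicity $j\ge1$ in $K_{X/X_1}$, so by \eqref{logram} its coefficient is at least $j-t(j+1)>0$. No other divisor occurs. Hence $\Theta$ is at least a positive multiple of $\mu^*D$, and $K_X+2tB$ is big.
\end{proof}

\begin{step}
A law of large numbers for divisors.
\end{step}

Let $\xi,\eta$ be nef and big real classes on a smooth projective variety of dimension $r\ge2$. Siu's inequality \cite[Theorem 2.2.15]{Laz} says that $\xi-\eta$ is big if $\xi^r>r\,\xi^{r-1}\eta$. Now assume $\eta^r=1$, and let $s$ be the largest number such that $\xi-s\eta$ is pseudoeffective. The Diskant inequality of Boucksom, Favre and Jonsson \cite[Theorem F]{BFJ} says that
\begin{equation}\label{diskant}
(u-s)^r\le u^r-\xi^r,\qquad\text{where } u=(\xi^{r-1}\eta)^{1/(r-1)}.
\end{equation}

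\begin{prop}\label{lln}
Let $I$ be as in Proposition \ref{branch}. There is an integer $l$ with the following property. If $j_1,\dots,j_l\in\N$ and the sets $I+j_a$ are pairwise disjoint, with union $J$, then the models of $M_J$ are of general type.
\end{prop}

\begin{proof}
\emph{One block.} Let $\pi\colon V\to X$ be the normalization of $X$ in $M_I$. Let $e=d^{|I|}$ be its degree and $R$ its ramification divisor. Since $B$ has simple normal crossings, $V$ has quotient singularities. So $V$ is $\Q$-factorial and Cohen--Macaulay, and $\pi$ is flat. Put
\[
\Lambda=\pi^*K_X+\tfrac12R.
\]
If $W$ is smooth and projective and $g\colon W\to V$ is generically finite and surjective, then
\begin{equation}\label{below}
K_W-g^*\Lambda=K_{W/X}-\tfrac12g^*R\ge0.
\end{equation}
To see this, let $w$ be a prime divisor of multiplicity $j$ in $K_{W/X}$. If $j=0$, then $w$ dominates a divisor of $V$ unramified over $X$, so $\ord_w g^*R=0$. If $j\ge1$, then $R\le\pi^*B$ and \eqref{logram} give $\ord_wg^*R\le j+1\le2j$.

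The local monodromy around a component of $B$ moves at least two of the $d$ sheets of some $M_i$, $i\in I$. By \eqref{disjoint} it moves at least $2e/d$ sheets of $\pi$. The multiplicity of this component in $\pi_*R$ is $e$ minus the number of cycles, hence at least $e/d$. Therefore $\frac1e\pi_*\Lambda\ge K_X+\frac1{2d}B$ is big.

Choose a divisor $H$ on $X$ so ample that
\[
P=\Lambda+\pi^*H\qquad\text{and}\qquad Q=\tfrac1e\pi_*P=\tfrac1e\pi_*\Lambda+H
\]
are ample. Fix $\varepsilon>0$ such that $\frac1e\pi_*\Lambda-\varepsilon Q$ is big. Then
\begin{equation}\label{slack}
\Lambda-\bigl(P-(1-\varepsilon)\pi^*Q\bigr)=\pi^*\bigl(\tfrac1e\pi_*\Lambda-\varepsilon Q\bigr)\quad\text{is big.}
\end{equation}
Also $e\pi^*Q-P=\pi^*\pi_*P-P$ is pseudoeffective, as one sees by taking $P$ effective.

\emph{Many blocks.} Take a model $\widehat X$ of $F$ on which each $\sigma^{j_a}$ induces a morphism $\widehat X\to X$. Pull back $V$ along these $l$ morphisms, and let $\widehat V$ be the fibred product of the results over $\widehat X$. It is finite and flat over $\widehat X$, and by \eqref{disjoint} its generic fibre is the spectrum of $M_J$. So $\widehat V$ is integral, with function field $M_J$. Let $W$ be a resolution of $\widehat V$. Denote by $\Lambda_a$, $P_a$, $Q_a$ the pull-backs of $\Lambda$, $P$, $\pi^*Q$ to $\widehat V$, or to $W$, by the $a$-th projection to $V$. The $P_a$ and $Q_a$ are nef and big, and the $Q_a$ come from $\widehat X$.

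Consider an intersection number of $r$ classes taken among the $P_a$ and $Q_a$. Compare it with the number obtained by changing every $P_a$ into $Q_a$. We claim:
\begin{enumerate}[(a)]
\item the first number lies between $0$ and $e^r$ times the second;
\item the two are equal if the $r$ indices are distinct.
\end{enumerate}
Claim (a) holds because all the classes are nef and $eQ_a-P_a$ is pseudoeffective. For (b), forget the $a$-th factor of $\widehat V$. This is a finite flat morphism of degree $e$, obtained from $\pi$ by base change, and the classes of index different from $a$ come from its target. Norms of line bundles commute with base change, so $P_a$ and $Q_a$ have the same norm. By the projection formula we may replace $P_a$ by $Q_a$, and we do so for one index after the other.

\emph{Choice of weights.} For positive reals $\lambda_a$ put $\bP=\sum\lambda_aP_a$ and $\bQ=\sum\lambda_aQ_a$. We show that if $l$ is large in terms of $r,e,\varepsilon$, then for suitable weights
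\begin{equation}\label{goal}
\bP-(1-\varepsilon)\bQ\quad\text{is big.}
\end{equation}
For $r=1$ this is clear from (b), so let $r\ge2$. Since $\bQ^r\ge\lambda_a^rQ_a^r$ for each $a$, the function $\bQ^r$ attains a minimum on the set $\prod\lambda_a=1$. At that point the numbers $\lambda_aQ_a\cdot\bQ^{r-1}$ are all equal, by Lagrange's rule. After rescaling,
\[
\bQ^r=1,\qquad\lambda_aQ_a\cdot\bQ^{r-1}=1/l\quad\text{for all }a.
\]
By Siu's inequality $\frac rl\bQ-\lambda_aQ_a$ is pseudoeffective, whence
\[
(\lambda_aQ_a)^2\cdot\bQ^{r-2}\le r/l^2.
\]
So in the expansion of $\bQ^r$ the terms with a repeated index add up to at most $\binom r2\cdot l\cdot r/l^2\le r^3/l$. By (a) and (b),
\[
|\bP^r-1|\le e^rr^3/l,\qquad|\bP^{r-1}\cdot\bQ-1|\le e^rr^3/l.
\]
Apply \eqref{diskant} with $\xi=\bP$ and $\eta=\bQ$. It gives $s\ge u-(u^r-\bP^r)^{1/r}$, and the right side tends to $1$ as $l\to\infty$, uniformly in the $j_a$. So $s>1-\varepsilon$ for large $l$, which proves \eqref{goal}.

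By \eqref{slack} and \eqref{goal} the class $\sum\lambda_a\Lambda_a$ is big. By \eqref{below}, so is $(\sum\lambda_a)K_W$.
\end{proof}

\begin{step}
End of the proof of Theorem \ref{geom}.
\end{step}

Let $A$ have positive density and take $A^*$ as in Lemma \ref{berg}. If $E(A^*)\ne\cl F$, then $A^*$ contains a good set by Lemma \ref{descent}, and a translate of this set lies in $A$. If $E(A^*)=\cl F$, take $I\subset A^*$ as in Proposition \ref{branch}. Infinitely many translates of $I$ lie in $A$, so we can choose $l$ of them that are pairwise disjoint. Their union is good by Proposition \ref{lln}. \qed

\section{Proof of the main theorem}

We return to the dense orbit of Section 2, with its notation $F_k$, $F$, $\sigma$, $v$. All the arithmetic statements will follow from the next proposition.

\begin{prop}[using (BL)]\label{key}
Let $f\in F_k[Y]$ be monic. There are an integer $c_0\ge0$ and finite extensions $F_k\subset L_0\subset L$, with $\sigma L\subset L$ and $v(L_0)\subset k\cup\{\infty\}$, together with finitely many progressions $\AP_j$ and roots $y_j\in L$ of $\sigma^{c_0}f$, such that:
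\begin{enumerate}[i)]
\item $\sigma^ny_j\in L_0$ for all $n\in\AP_j$;
\item for $n$ outside a set of density zero, $f(x_{n+c_0},Y)$ is defined and each of its roots in $k$ equals $y_j(n)$ for some $j$ with $n\in\AP_j$.
\end{enumerate}
\end{prop}

By Lemma \ref{dml} we may assume that $f$ has no repeated factor. Call $n$ \emph{regular} if the coefficients of $f$ are regular at $x_{n+c_0}$ and the discriminant does not vanish there. By the same lemma, the other $n$ form a set of density zero.

Take $c_0$, $c$ and $F'=F(z)$ as in Lemma \ref{indep}. The element $\sigma z$ and the conjugates of $z$ over $F_k$ lie in $F(z)$. Adjoin to $F_k(z)$ a large enough finite Galois extension of $k$. We obtain a finite Galois extension $L/F_k$ with $\sigma L\subset L$ and $LF=F'$, and we may assume that the monic irreducible factors of $\sigma^{c_0}f$ over $F'$ have coefficients in $L$. Put $k'=L\cap\cl k$, and let $k''\supset k'$ be the residue field of $v$ on $L$. It is finite over $k$.

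Let $g$ be one of these factors and let $n$ be regular. The coefficients of $\sigma^ng$ are integral over the local ring of $x_0$, so $g_n=v(\sigma^ng)\in k''[Y]$ is defined. We have $f(x_{n+c_0},Y)=\prod_g g_n$.

\begin{step}\label{useBL}
If $\deg g\ge2$, the regular $n$ for which $g_n$ has a root in $k$ form a set of density zero.
\end{step}

Otherwise, for some $a\in\N$, the set $A$ of those $n$ for which $a+cn$ has this property has positive density. Let $y$ be a root of $g$. By Lemma \ref{indep} the triple $(F',\sigma^c,y)$ satisfies \eqref{disjoint} over $\Omega=\cl k$. Hence the set $A^*$ of Lemma \ref{berg} contains a set $I$ that is good for it.

Choose a dense affine open set $U\subset X$ on which the coefficients of the $\sigma^{c_0+ci}f$, $i\in I$, are regular. Let $\mc R$ be the integral closure of $k[U]$ in $L$, and put
\[
W=\operatorname{Spec}\mc R[Y_i:i\in I]\big/\bigl((\sigma^{ci}g)(Y_i):i\in I\bigr).
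\]
This $k'$-scheme is finite and flat over $\operatorname{Spec}\mc R$. By \eqref{disjoint} it is geometrically integral, and its function field over $\cl k$ is $F'(\sigma^{ci}y:i\in I)$. So over some finite extension of $k''$ it has a dominant rational map to a variety of general type of positive dimension.

Suppose that $n+I\subset A$ and that $x_{n'}\in U$, where $n'=a+cn$. The homomorphism $\mc R\to k''$ given by $\beta\mapsto\beta(n')$ carries $\sigma^{ci}g$ to $g_{n'+ci}$, which has a root in $k$. We obtain a point of $W(k'')$ above $x_{n'}$. These $n'$ form a set of positive density, so the points $x_{n'}$ are Zariski dense by Lemma \ref{dml}. As $W$ is geometrically integral and finite over $U$, the set $W(k'')$ is Zariski dense. This contradicts (BL).

\begin{step}
The linear factors give rational values periodically.
\end{step}

Let $\Delta\subset\Gal(L/F_k)$ be the decomposition group of $v$ and let $L_0$ be its fixed field. The residue field of $v$ on $L_0$ is the same as on $F_k$, namely $k$.

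Let $y\in L$ be a root of $\sigma^{c_0}f$, and suppose that $n$ is regular and $y(n)\in k$. Each $\delta\in\Delta$ induces a $k$-automorphism of $k''$, so $v(\delta\sigma^ny)=v(\sigma^ny)$. Both $\delta\sigma^ny$ and $\sigma^ny$ are roots of $\sigma^{n+c_0}f$, and $v$ is injective on these roots because $n$ is regular. Hence $\sigma^ny\in L_0$.

Since $\sigma$ preserves $F_k$ and $L$, the map $\gamma\mapsto\sigma^{-1}\gamma\sigma$ on $\Gal(\cl F/F_k)$ induces an endomorphism $\tau$ of the finite group $\Gal(L/F_k)$. We have $\sigma^ny\in L_0$ if and only if $\tau^n(\Delta)$ fixes $y$. The sequence $\tau^n$ is eventually periodic. So, up to a finite set, $\{n:\sigma^ny\in L_0\}$ is a finite union of progressions contained in it. We pair each of these with $y$, and let $y$ run over the roots of $\sigma^{c_0}f$ in $L$. Together with Step \ref{useBL}, this proves Proposition \ref{key}. \qed

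\begin{step}
End of the proof of Theorems \ref{main2} and \ref{main}.
\end{step}

Collect the $b_j(n)$ and enough of their shifts in a vector $\mathbf u(n)\in k^h$. For large $n$ we have $\mathbf u(n+1)=C(n)\mathbf u(n)$, where $C$ is a matrix over $k(t)$. So the points $(n,\mathbf u(n))$ eventually form an orbit of
\[
(t,\mathbf u)\mapsto(t+1,C(t)\mathbf u).
\]
By Step \ref{dense} it suffices to treat the indices in one progression $n_0+m\N$. There we have a dense orbit $x_n=(n_0+mn,\mathbf u(n_0+mn))$ in a closed subvariety $X\subset\mathbb A^1\times\mathbb A^h$, for a map which translates $t$ by $m$ and is still linear in $\mathbf u$. The equation of index $n_0+mn$ is $f(x_n,Y)=0$, where $f$ is monic and its other coefficients are coordinates of $\mathbf u$.

Apply Proposition \ref{key}, and let $y$ be one of the $y_j$. For every $n$ the value $y(n)$ is finite and is a root of $f(x_{n+c_0},Y)$. It lies in $k$ for $n\in\AP_j$. It remains to find a recurrence for it.

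Take the closure in $\mathbb P^h_{k(t)}$ of the generic fibre of $X\to\mathbb A^1$. Let $\widetilde X$ be its normalization in $L$, and let $D$ be the pull-back of the hyperplane at infinity. Each $\sigma^iy$ lies in $L$, and is a root of a monic polynomial whose other coefficients are linear forms in $\mathbf u$ over $k(t)$. The poles of these coefficients are bounded by $D$, hence so are the poles of $\sigma^iy$. Thus all the $\sigma^iy$ lie in $H^0(\widetilde X,D)$, which has finite dimension over $k(t)$. We get a nontrivial relation $\sum p_i(t)\sigma^iy=0$ with $p_i\in k[t]$. Applying $v\circ\sigma^n$ gives
\[
\sum p_i(n_0+mn)\,y(n+i)=0\qquad\text{for all }n.
\]
Composing $y(n)$ with a $k$-linear projection $\cl k\to k$, we obtain an element of $\mc D(k)$ that agrees with $y(n)$ on $\AP_j$. We put its $n$-th term in position $n_0+m(n+c_0)$ and fill the other positions with zeros. The sequences so obtained, with the corresponding progressions, satisfy Theorem \ref{main2}.

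Under the hypothesis of Theorem \ref{main}, the complement of the union of the progressions in Theorem \ref{main2} has density zero. It is eventually periodic, so it is finite. Choose one of the $a_j$ on each residue class modulo a common period, interlace, and correct finitely many terms. The result is a solution in $\mc D(k)$. \qed

\begin{rem}
For recurrences with constant coefficients the coordinate $t$ can be omitted, and the argument gives solutions in $\mc H(k)$. Replacing $t\mapsto t+1$ by $t\mapsto qt$, with $q\in k^*$ not a root of unity, gives both theorems for recurrences with coefficients in $k[q^n]$.
\end{rem}

\section{Proofs of the other statements}

\begin{proof}[Proof of Corollary \ref{pisot}]
For i), apply Theorems \ref{main} and \ref{main2} to $Y^d-b(n)$.

For ii), recall that a D-finite series over a number field is a $G$-function when the conjugates of its $n$-th coefficient, and a common denominator of its first $n$ coefficients, grow at most exponentially. A common denominator of the $b_j(n)$ is a denominator of the root $a(n)$. Moreover $|a(n)|\le1+\max_j|b_j(n)|$ in every complex embedding. So both conditions pass to $a$.
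\end{proof}

\begin{proof}[Proof of Theorem \ref{orbits}]
We may work in the situation reached in Step \ref{dense}; for ii) this only removes some initial terms. Over a dense open subset of $X$, the reduced scheme of $V$ is given by a monic equation $f(x,Y)=0$, with $f=1$ if $\pi$ is not dominant. Apply Proposition \ref{key}. By its part ii) and Lemma \ref{dml}, $\mc N$ is contained in $\bigcup(\AP_j+c_0)$ up to a set of density zero.

Conversely let $n\in\AP_j$, and let $\mc O$ be the valuation ring of $v$ in $L_0$. The map $\phi^{n+c_0}$ is defined at $x_0$, so it gives an $\mc O$-point of $X$ that reduces to $x_{n+c_0}$. The root $\sigma^ny_j\in L_0$ lifts the corresponding $L_0$-point to $V$. As $\pi$ is proper, this lift extends over $\mc O$. Its reduction is a point of $V(k)$ above $x_{n+c_0}$. Hence $\AP_j+c_0\subset\mc N$, and i) follows.

If $\mc N$ has positive density, there is at least one pair, say $(a+m\N,y)$. The field
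\[
F_k(\sigma^{a+mn}y:n\ge0)\subset L_0
\]
is finite over $F_k$ and stable under $\sigma^m$. The field $k$ is algebraically closed in it, since $v$ is the identity on $\cl k$. So it is the function field of a geometrically integral variety $V'$, with a generically finite dominant map $\rho\colon V'\dashrightarrow X$. The endomorphism $\sigma^m$ defines $\psi$, with $\rho\circ\psi=\phi^m\circ\rho$. The element $\sigma^ay$ defines $s$, with $\pi\circ s=\phi^{a+c_0}\circ\rho$. These two identities give ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{auto}]
Suppose that $\mc N$ has positive density. Theorem \ref{orbits} gives finite extensions $\cl k(X)\subset\cl k(V)\subset\cl k(V')$ and an endomorphism $\psi^*$ of $\cl k(V')$ that restricts to the automorphism $(\phi^m)^*$ of $\cl k(X)$. Comparing degrees, $\psi^*$ is an automorphism. Hence $\phi^m$ permutes the finitely many prime divisors of $X_{\cl k}$ that ramify in $\cl k(V')$. These include all the components of the branch divisor of $\pi$, which are therefore periodic.
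\end{proof}

\end{document}
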